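# Multiradial SLE with many curves: large deviations, rigidity, free field fluctuations and bulk universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the curves of $n$-radial $\mathrm{SLE}_\kappa$, $\kappa\le4$, as $n\to\infty$. Their height function satisfies a large deviation principle at speed $n^2/\kappa$, where $\kappa$ may depend on $n$ in any way. The rate function is a Dirichlet energy on foliations, and it is the large-$n$ limit of the multiradial Loewner energy. For arbitrary starting points we prove three further results. In the bulk, every curve stays within $O(\log n/n)$ of an explicit analytic curve. The height fluctuations converge to the Gaussian free field. At scale $1/n$, the curves converge to a universal translation-invariant line ensemble.

## 1. Introduction

### 1.1 Previous results

Multiradial $\mathrm{SLE}_\kappa$ consists of $n$ disjoint random curves from the unit circle to the origin. It is the Loewner evolution driven by circular Dyson Brownian motion with $\beta=8/\kappa$ [Ca, HL]. Two limits have been studied.

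*Fixed $n$, $\kappa\to0$.* Following the chordal result of Peltola and Wang [PW], Abuzaid, Healey and Peltola proved a large deviation principle (LDP) in finite time [AHP1] and then in infinite time [AHP2]; see also [MT]. The rate function is the multiradial Loewner energy.

*Fixed $\kappa$, $n\to\infty$.* The Loewner maps converge to a deterministic flow governed by a complex Burgers equation. This is due to del Monaco and Schleißinger [dMS] in the chordal case (see also [HK]) and to Hotta and Schleißinger [HS] in the radial case. Campbell, Luh and Margarint [CLM] obtained rates of convergence. These results describe the outer boundary of the region swept out by the curves. They do not see the curves inside that region.

For log-gases and Dyson Brownian motion, the large-$n$ theory includes large deviations [GZ], Gaussian fluctuations [Jo], rigidity and bulk universality [BEY], and the local limit $\mathrm{Sine}_\beta$ [VV]. We prove a counterpart of each for the SLE curves. To my knowledge all four are new, as is the limit shape of the curves.

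### 1.2 Setting

We lift the punctured disc to the upper half-plane $\mathbb H$ by $z\mapsto e^{iz}$. Write $\mathcal C=\mathbb H/2\pi\mathbb Z$ and $(f,g)=\int_{\mathcal C}fg$. Let $n\ge2$, $\kappa\in(0,4]$ and $0<\theta^1<\dots<\theta^n\le2\pi$. The process is defined by $h_0(z)=z$, $\theta^j_0=\theta^j$ and
$$
\partial_th_t(z)=\sum_{j=1}^n\cot\frac{h_t(z)-\theta_t^j}{2},\qquad
d\theta^j_t=2\sum_{k\ne j}\cot\frac{\theta_t^j-\theta_t^k}{2}\,dt+\sqrt\kappa\,dW^j_t .
$$
Put $\theta_t^{j+n}=\theta_t^j+2\pi$. The flow generates disjoint simple curves $\gamma^j$, $j\in\mathbb Z$, from $\theta^j$ to $i\infty$, with $\gamma^{j+n}=\gamma^j+2\pi$. The **height function** $H:\overline{\mathbb H}\to\mathbb Z$ equals $j$ on $\gamma^j$ and in the *gap* between $\gamma^j$ and $\gamma^{j+1}$.

Define
$$
A(z)=\frac12+\frac z{2\pi}+\frac i\pi\log(1-e^{iz}),\qquad L(z)=\sum_{j=1}^nA(z-\theta^j),\qquad \ell=\operatorname{Re}L .
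$$
On $\mathbb R\setminus2\pi\mathbb Z$ we have $\operatorname{Re}A(x)=\lfloor x/2\pi\rfloor+1$, so $\ell$ is the harmonic extension of $H|_{\mathbb R}$. Since $2\pi A'=(1+e^{iz})/(1-e^{iz})$, at $z=x+iy$ we have
$$
\partial_x\ell=\operatorname{Re}L'\ge\frac n{2\pi}\tanh\frac y2,\qquad |L'|\le\frac n{2\pi}\coth\frac y2 .\tag{1}
$$
Let $G$ be the Dirichlet Green function of $\mathcal C$, normalized by $G(z,w)\sim-\log|z-w|$. Set
$$
\mathcal E(\mu)=\frac1{4\pi^2}\iint G\,d\mu\,d\mu,\qquad b=\frac{4-\kappa}{4\pi}.
$$

### 1.3 Results

Let $\mathcal X$ be the Polish space of continuous $u:\overline{\mathbb H}\to\mathbb R$ with $u(z+2\pi)=u(z)+1$, under locally uniform convergence. Let $u_n\in\mathcal X$ equal $j/n$ on $\gamma^j$, be affine on each $[\theta^j,\theta^{j+1}]$, and be bounded and harmonic in each gap. Thus $|u_n-H/n|\le1/n$.

For a non-atomic probability measure $\nu$ on $(0,2\pi]$, put $u_\nu(z)=\int\operatorname{Re}A(z-\theta)\,d\nu(\theta)$. Let $\mathcal M_\nu$ be the set of $u\in\mathcal X$ such that $u=u_\nu$ on $\mathbb R$ and the sets $\{u>a\}$ and $\{u<a\}$ are connected for every $a\in\mathbb R$. These functions describe possibly degenerate foliations by curves from $\mathbb R$ to $i\infty$.

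**Theorem 1 (large deviations).** *Let $\kappa=\kappa_n\in(0,4]$ be any sequence. Suppose that $\frac1n\sum_{j=1}^n\delta_{\theta^j}\to\nu$, with $\nu$ non-atomic. Then $u_n$ satisfies the LDP in $\mathcal X$ with speed $n^2/\kappa_n$ and good rate function*
$$
I(u)=\begin{cases}\displaystyle\pi\int_{\mathcal C}|\nabla(u-u_\nu)|^2&\text{if }u\in\mathcal M_\nu\text{ and }\nabla(u-u_\nu)\in L^2(\mathcal C),\\[4pt] +\infty&\text{otherwise.}\end{cases}
$$

The limit shape is therefore the foliation by level lines of $u_\nu$. In the disc, these are the preimages of rays under the starlike map $\zeta\mapsto\zeta\exp\big(-2\int\log(1-\zeta e^{-i\theta})\,d\nu(\theta)\big)$.

The next three theorems make no assumption on the starting points.

**Theorem 2 (rigidity).** *For every $p>0$ there are $C$ and $n_0$ such that, for all $n\ge n_0$, all $\kappa\in(0,4]$ and all starting points,*
$$
\mathbb P\Big[\sup_{1/n\le\operatorname{Im}z\le\log n}|H(z)-\ell(z)|>C(1+\sqrt\kappa\log n)\Big]\le n^{-p}.
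$$

By (1), in any compact subset of $\mathcal C$ each $\gamma^j$ then lies within $O(\log n/n)$ of the curve $\{\ell=j\}$.

**Theorem 3 (free field fluctuations).** *Fix $\kappa\in(0,4]$. For any sequence of starting configurations and any $f\in C_c^\infty(\mathcal C)$,*
$$
\big(H-\ell-b\operatorname{Arg}L',\,f\big)\ \Longrightarrow\ \mathcal N\big(0,\kappa\,\mathcal E(f)\big).
$$
*That is, $H-\ell-b\operatorname{Arg}L'$ converges to $\sqrt\kappa/2\pi$ times the Gaussian free field with covariance $G$.*

Now let $f\in C_c^\infty(\mathcal C)$ be a probability density, and sample $z$ from $f$ independently of the curves. Let $S_n$ be the image of the curves under $w\mapsto L'(z)(w-z)$, together with their height function modulo constants. Call two configurations **$\varepsilon$-close** if, on $B(0,1/\varepsilon)$, the first is the pull-back of the second by a holomorphic map $\Phi$ with $|\Phi(w)-w|\le\varepsilon$.

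**Theorem 4 (bulk universality).** *For each $\kappa\in(0,4]$ there is a random configuration $S_\infty$ in $\mathbb C$, whose law depends only on $\kappa$, with the following property. For $n\ge n_0(\kappa,f)$ and any starting points, $S_n$ and $S_\infty$ can be coupled to be $n^{-1/50}$-close with probability at least $1-n^{-1/50}$.*

*The limit is a translation-invariant, locally finite family of disjoint simple curves, each tending to infinity in both directions. Almost surely its height function is $\operatorname{Re}w+O(\log|w|)$ as $w\to\infty$.*

Finally, let $\mathcal J_n$ be the multiradial Loewner energy of [AHP1, AHP2], defined on simple radial multichords $\gamma$ with the given starting points. Write $u_n^\gamma$ for the function $u_n$ built from $\gamma$. Metrize $\mathcal X$ by $d(u,v)=\sum_{Y\ge1}2^{-Y}\min(1,\sup_{\operatorname{Im}z\le Y}|u-v|)$.

**Corollary 5.** *If the starting points are as in Theorem 1, then $n^{-2}\mathcal J_n$ $\Gamma$-converges to $I$. That is, for every $u\in\mathcal X$, the upper and lower limits as $n\to\infty$ of $n^{-2}\inf\{\mathcal J_n(\gamma):d(u_n^\gamma,u)<\varepsilon\}$ both tend to $I(u)$ as $\varepsilon\to0$.*

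### 1.4 Method

We start from the martingale that couples SLE to the free field [SS, Du, MS1], written for Dyson drivers by Katori and Koshida [KK1]. It equals a smoothed height plus a multiple of the winding of the curves. The work lies in removing the winding, and we use three ideas.

1. By Koebe's theorem, the winding has bounded gradient in the hyperbolic metric. This allows a Peierls argument against crowding of the curves (§3).
2. Where many curves pass, the winding is bounded for topological reasons. Balayage reduces the LDP to that set (§4).
3. Given every $K$-th curve, the other curves form independent blocks. Each block forgets its starting points and so becomes mirror symmetric (§§5–7).

## 2. Preliminaries

In §§2–4, the constants $c,C>0$ are absolute unless stated otherwise. We use Koebe's theorems and Beurling's estimate freely [La]. Oscillations over a ball refer to its intersection with the half-plane.

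### 2.1 Known facts

The following hold for $\kappa\le4$.

**(P1)** Half-watermelon SLE is the unique law on disjoint simple curves, from distinct boundary points to a common boundary point, under which each curve given the others is chordal $\mathrm{SLE}_\kappa$ in its component ([MS2, §4], [HWY, §2.3]).

**(P2)** In $\mathbb H$ with target $\infty$, half-watermelon SLE is generated by
$$
\partial_tg_t=\sum_j\frac2{g_t-x_t^j},\qquad dx_t^j=\sum_{k\neq j}\frac{4\,dt}{x_t^j-x_t^k}+\sqrt\kappa\,dW_t^j
$$
([HWY], [KK2]).

**(P3)** The multiradial curves are simple and disjoint, and they tend to the origin. Given one of them, the others form a half-watermelon SLE in the slit disc [HPW, Theorem 1.3 and Propositions 4.1, 4.2].

Let $J\subset\mathbb Z$ be nonempty and $n$-periodic, and write $\gamma^J=(\gamma^j)_{j\in J}$. For consecutive elements $j<k$ of $J$, the **band** $\Omega$ is the domain between $\gamma^j$ and $\gamma^k$. Its *base* is $(\theta^j,\theta^k)$ and its *size* is $k-j$.

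By (P1) and (P3), the curves inside a band, given all the other curves in $\mathcal C$, have the resampling property. They therefore form a half-watermelon SLE. Hence:

**(P4)** Given $\gamma^J$, the bands of one period contain independent half-watermelon SLEs.

### 2.2 Deterministic estimates

Define
$$
\ell_t(z)=\sum_{j=1}^n\operatorname{Re}A(h_t(z)-\theta_t^j),\qquad \varphi_t=\ell_t-b\arg h_t',
$$
where the argument is continuous in $t$ and vanishes at $t=0$. For $r<\min(1,\operatorname{Im}z)$, let $\sigma_z(r)$ be the first time that a curve meets $\overline B(z,r)$.

Let $V$ be a ray from $z$. We say that $\gamma^l$ and $\gamma^m$ *alternate $N$ times* on $V$ if $V$ contains points $p_1,q_1,\dots,p_N,q_N$, in this order, with $p_s\in\gamma^l$ and $q_s\in\gamma^m$.

**Lemma 6.**

(a) *If $(\theta_t^j,\theta_t^{k+1})$ has harmonic measure at least $1-\varepsilon\ge\frac12$ from $h_t(z)$, then $j-\varepsilon n\le\ell_t(z)\le k+\varepsilon n$.*

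(b) *If $t=\sigma_z(r)<\infty$ and $r\le cR$, then*
$$|\ell_t(z)-H(z)|\le\operatorname{osc}_{B(z,R)}H+1+Cn\sqrt{r/R}.$$

(c) *Let $t=\sigma_z(r)<\infty$ and $N\geq1$. Suppose that for each $l$, either $\gamma^l$ misses $V$, or some $\gamma^m$ with $m\ne l$ meets $\overline B(z,r)$ and does not alternate $N$ times with $\gamma^l$ on $V$. Then $|\arg h_t'(z)|\le CN$.*

*Proof.* (a) The function $\operatorname{Re}A$ equals $\frac12$ on the imaginary axis and is at least $1$ on the positive real axis. By the maximum principle, it dominates the harmonic measure of $(0,\infty)$ in the first quadrant. So each summand in
$$
\ell_t(z)=j-n+\sum_{l=j-n+1}^{j}\operatorname{Re}A(h_t(z)-\theta_t^l)
$$
is at least $1-\varepsilon$. The upper bound is symmetric.

(b) By Beurling's estimate, Brownian motion from $z$ leaves the slit half-plane inside $B(z,R)$ with probability at least $1-C\sqrt{r/R}$. A boundary point at which $H=j$ is mapped by $h_t$ into $(\theta_t^{j-1},\theta_t^{j+1})$. Now apply (a).

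(c) Consider
$$\alpha(\zeta)=\arg\frac{\zeta-h_t(z)}{h_t^{-1}(\zeta)-z}.$$
It is harmonic in $\mathbb H$ and continuous on $\overline{\mathbb H}$. Since $h_t^{-1}(\zeta)-\zeta$ is bounded, we may take the branch that tends to $0$ at infinity. By continuity in $t$, this branch satisfies $\alpha(h_t(z))=\arg h_t'(z)$.

As $\zeta$ runs along $\mathbb R$, the point $h_t^{-1}(\zeta)$ runs along $\mathbb R$ and up and down each slit. A completed slit contributes nothing to the change of $\arg(\cdot-z)$. The maximum principle therefore gives $|\arg h_t'(z)|\le2\pi+w$, where $w$ is the largest absolute increment of $\arg(\cdot-z)$ along an initial arc of some $\gamma^l[0,t]$.

If $\gamma^l$ misses $V$, its increments are at most $2\pi$. Otherwise, let $P$ be the union of $\gamma^m$ and a segment from $z$ to a point of $\gamma^m\cap\overline B(z,r)$. Then $\gamma^l(0,t]\subset\mathbb H\setminus P$. On $\mathbb H\setminus P$ there is a continuous branch of $\arg(\cdot-z)$, and it is constant on each component of $(V\cap\mathbb H)\setminus P$.

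An increment larger than $2\pi(N+2)$ would force $\gamma^l[0,t]$ to meet $N+1$ such components. The points of $P$ that separate these meeting points lie outside $\overline B(z,r)$, hence on $\gamma^m$. So the two curves would alternate $N$ times, contrary to the hypothesis. ∎

### 2.3 The martingale

Put $c_j=c_j(z)=\cot\frac{h_t(z)-\theta_t^j}2$. Itô's formula and the identity $(c_j-c_k)\cot\frac{\theta_t^j-\theta_t^k}2=1+c_jc_k$ give
$$
d\sum_j\log\sin\frac{h_t-\theta_t^j}2=\Big(\frac12-\frac\kappa8\Big)\sum_jc_j^2\,dt-\frac{\sqrt\kappa}2\sum_jc_j\,dW^j+(\text{real constant})\,dt .
$$
Also $d\log h_t'=-\frac12\sum_j(1+c_j^2)\,dt$ and $A(z)=\frac i\pi\log\sin\frac z2+\text{const}$. Hence
$$
d\varphi_t(z)=\frac{\sqrt\kappa}{2\pi}\sum_j\operatorname{Im}c_j(z)\,dW^j,\qquad\varphi_0=\ell .
$$
Let $G_t$ be the Green function of the slit cylinder. Hadamard's formula $dG_t(z,w)=-\sum_j\operatorname{Im}c_j(z)\operatorname{Im}c_j(w)\,dt$ yields
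$$
\langle\varphi(z),\varphi(w)\rangle_t=\frac\kappa{4\pi^2}(G-G_t)(z,w).\tag{2}
$$
On the diagonal, $G-G_t$ is the decrease of the logarithm of the conformal radius of the slit disc at $e^{iz}$. So by Koebe's theorem,
$$
\langle\varphi(z)\rangle_{\sigma_z(r)}\le C\kappa\,(1+\operatorname{Im}z+\log(1/r)).\tag{3}
$$
If curves attached to $\mathbb R$ come within distance $r$ of $z$ or of $w$, Beurling's estimate bounds the Green function of their complement by
$$
k_r(z,w)=\min\{G(z,w),\,C(z,w)\sqrt r\}.\tag{4}
$$
Here $C(z,w)$ is deterministic and locally bounded off the diagonal.

For $f\in C_c^\infty(\mathcal C)$, define $N_t^f=\frac{\sqrt\kappa}{2\pi}\sum_j\int_0^t(\operatorname{Im}c_j,f)\,dW^j$. Then
$$
\langle N^f\rangle_t=\kappa\mathcal E(f)-\frac\kappa{4\pi^2}(f,G_tf)\le\kappa\mathcal E(f).\tag{5}
$$

For a band $\Omega$ of $J$ between $\gamma^j$ and $\gamma^k$, let $\psi:\Omega\to\mathbb H$ be the conformal map that sends the base to $(-1,1)$ and $i\infty$ to $\infty$. Take $\arg\psi'=0$ on the base. On $\Omega$ define
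$$
\ell^J=j+\sum_{j<l<k}\Big(1-\frac1\pi\arg\big(\psi-\psi(\theta^l)\big)\Big),\qquad\varphi^J=\ell^J-b\arg\psi',\qquad X^J=\varphi^J-\ell .
$$
The function $X^J$ is $2\pi$-periodic and harmonic off $\gamma^J$. Let $G^J$ be the Green function of $\mathcal C\setminus\gamma^J$.

**Lemma 7.** *We have*
$$\mathbb E[N^f_\infty\mid\gamma^J]=(X^J,f),\qquad \operatorname{Var}(N_\infty^f\mid\gamma^J)\le\frac\kappa{4\pi^2}(f,G^Jf).$$
*Consequently, for $a>0$,*
$$
\mathbb E(X^J,f)^2\le\kappa\mathcal E(f),\qquad\mathbb P[(X^J,f)\ge a]\le e^{-a^2/(2\kappa\mathcal E(f))}.\tag{6}
$$

*Proof.* We first identify $\varphi_\infty$. Let $\psi_l$ be the map $\psi$ for the gap between $\gamma^l$ and $\gamma^{l+1}$. The map $h_t\circ\psi_l^{-1}$ is real on an interval that increases to $\mathbb R$ as $t\to\infty$. By reflection, it is univalent on discs that exhaust $\mathbb C$.

By Koebe's distortion theorem, this map converges to the identity after normalization by increasing real affine maps. Hence $\arg h_t'\to\arg\psi_l'$ in the gap, and $\ell_t\to l$ there by Lemma 6(a). So $\varphi_\infty=l-b\arg\psi_l'$ in that gap.

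Each curve is a conformal image of chordal $\mathrm{SLE}_\kappa$, so its compact subarcs in $\mathbb H$ have box dimension less than $2$ [RS, §8]. By (3), $\int|f(z)|\,\langle\varphi(z)\rangle_\infty\,dz<\infty$ almost surely. The stochastic Fubini theorem, localized with the increasing process $\int|f|\langle\varphi\rangle_t$, gives $N_\infty^f=(\varphi_\infty-\ell,f)$.

Now condition on $\gamma^J$ and use (P4) and (P2) in each band. The computations above hold for the chordal flow, with $\cot(z/2)$ replaced by $2/z$ and $\operatorname{Re}A$ by $1-\frac1\pi\arg z$. Pull the chordal martingale back by $\psi$ and add $j-b\arg\psi'$. The resulting process starts at $\varphi^J$. By the chain rule, it ends at the same function $\varphi_\infty$.

Thus $\int_\Omega(\varphi_\infty-\varphi^J)f$ is the terminal value of a martingale that starts at $0$ and has bracket at most $\frac{\kappa}{4\pi^2}\iint_{\Omega\times\Omega}G^J(z,w)f(z)f(w)$. Summing over the independent bands proves the first two claims. Then (6) follows from (5) and Jensen's inequality, applied to the square and to exponentials. ∎

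## 3. Crowding and rigidity

**Proposition 8.** *There are absolute constants $c_0>0$ and $m_0$ with the following property. Let $z\in\overline{\mathbb H}$, $R\le1$, $r\le c_0R$, and let $m$ be an integer with $m_0\le m\le n$. If $\operatorname{osc}_{B(z,R)}\ell\le c_0m$, then*
$$
\mathbb P\big[\operatorname{osc}_{B(z,r)}H\ge4m\big]\le n\,(r/R)^{c_0m^2/\kappa}.
$$

*Proof.* On this event, $4m$ consecutive curves meet $B(z,r)$. At most $c_0m$ of them start in $B(z,R)$. So there are $j$ and $k=j+m$ such that $\gamma^j$ and $\gamma^k$ meet $B(z,r)$, while $[\theta^j,\theta^k]$ misses $B(z,R)$. Let $J=\{j,k\}+n\mathbb Z$. Let $\Omega$ be the band between the two curves, and let $\omega$ be the harmonic measure of $\gamma^k$ in $\Omega$.

*A chain of balls.* Some segment in $B(z,r)$ crosses $\Omega$ from $\gamma^j$ to $\gamma^k$. It contains a point $w_0$ with $\omega(w_0)=\frac12$. Take points $w_1,w_2,\dots$ at unit hyperbolic spacing along the geodesic $\{\omega=\frac12\}$, and put $d_s=\operatorname{dist}(w_s,\partial\Omega)$. By Koebe's theorem, $d_{s+1}\asymp d_s$ and $|w_{s+1}-w_s|\le Cd_s$, and the balls $B_s=B(w_s,cd_s)$ are disjoint.

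Define $q$ by $2^{-q-1}R<d_0\le2^{-q}R$. Since $d_0\le2r$, we have $q\ge\log_2(R/r)-2$. We keep only the indices $s\le cq$, with $c$ small enough that $d_s+|w_s-w_0|\le2^{-q/2}R$ for all of them.

*The gradient is large on each ball.* On $B_s$ we have $\omega\in[\frac14,\frac34]$, and Koebe's theorems give
$$
|\nabla\omega|\ge c/d_s,\qquad|\nabla\arg\psi'|=|\psi''/\psi'|\le C/d_s .
$$
The harmonic function $\ell^J-j-(m-1)\omega$ vanishes on both curves and lies in $[0,m]$ on the base. By Beurling's estimate and Harnack's inequality, its gradient on $B_s$ is at most $Cm2^{-q/4}/d_s$. Finally, $|\nabla\ell|\le Cc_0m/d_s$ on $B_s$. For $c_0$ small and $m_0$ large, we conclude that
$$
|\nabla X^J|\ge cm/d_s\quad\text{on }B_s .
$$

*Counting chains.* Choose dyadic radii $r_s\asymp d_s$ and points $p_s\in r_s\mathbb Z^2$ with $B(p_s,r_s)\subset B_s$. Choose directions $e_s\in\{\pm1,\pm i\}$ with $r_s\,\partial_{e_s}X^J(p_s)\ge cm$. For given $q$, there are $O(4^q)$ choices for the first triple $(r_s,p_s,e_s)$ and $O(1)$ choices for each later one. So there are at most $C^q$ chains.

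Fix a chain. Let $\rho_s$ be a fixed smooth radial bump of mass one, rescaled to $B(p_s,r_s)$. Put $v=\sum_sr_s\rho_se_s$ and $f=-\operatorname{div}v$. The balls are disjoint in $\mathcal C$, so
$$\mathcal E(f)\le\frac1{2\pi}\int|v|^2\le Cq.$$
If this chain occurs, the mean value property gives $(X^J,f)=\sum_sr_s\,\partial_{e_s}X^J(p_s)\ge cmq$. By (6), this has probability at most $e^{-cm^2q/\kappa}$.

Sum over the chains, over $q$, and over the $n$ residues of $j$. The factor $C^q$ is absorbed because $m^2/\kappa\ge m_0^2/4$. ∎

**Proof of Theorem 2.** Constants may depend on $p$. We work in the strip $\frac1{2n}\le\operatorname{Im}z\le2\log n$, where $|\nabla\ell|\le Cn^2$. Put $r=n^{-7}$, and fix a periodic square grid in the strip with mesh between $r/20$ and $r/10$. With probability at least $1-n^{-p}$, both of the following hold.

1. The oscillation of $H$ is at most $C$ on every ball of radius $n^{-4}/2$ centred in the strip. This follows from Proposition 8, with radii $n^{-4}$ and $n^{-3}$ and a large constant $m$, and a union bound.
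2. Every grid point $w$ satisfies $\sup_{t\le\sigma_w(r)}|\varphi_t(w)-\ell(w)|\le C\sqrt\kappa\log n$. This follows from (3), the exponential martingale inequality and a union bound.

Assume both. Let $z\in\gamma^j$ with $1/n\le\operatorname{Im}z\le\log n$. In the row of the grid point nearest to $z$, let $w$ be the rightmost grid point within distance $r$ of $\gamma^j$. Then the horizontal ray from $w$ to the right misses $\gamma^j$.

Let $t=\sigma_w(r)$. Lemma 6(c), with $m=j$ and $N=1$, gives $|\arg h_t'(w)|\le C$. Lemma 6(b) and item 1 give $|\ell_t(w)-j|\le C$. Since $\ell$ increases along horizontal lines, item 2 yields
$$
\ell(z)\le\ell(w)+1\le j+C(1+\sqrt\kappa\log n).
$$
The leftmost grid point gives the matching lower bound.

A point in the gap between $\gamma^j$ and $\gamma^{j+1}$ lies on a horizontal segment with both ends on $\gamma^j\cup\gamma^{j+1}$. The bound extends to it by the same monotonicity of $\ell$. ∎

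## 4. The large deviation principle

Since $\nu$ has no atoms, $u_\nu$ is uniformly continuous and $\ell/n\to u_\nu$ uniformly on $\mathbb H$. Also $u_n\to u_\nu$ uniformly on $\mathbb R$.

### 4.1 Exponential tightness

Fix $\delta\in(0,1)$ and $Y$. Apply Proposition 8 on a finite net, with $m=\lfloor\delta n\rfloor$ and a small $R=R(\delta)$. This gives
$$
\lim_{r\to0}\limsup_{n\to\infty}\frac{\kappa_n}{n^2}\log\mathbb P\Big[\sup_{\operatorname{Im}z\le Y}\operatorname{osc}_{B(z,r)}u_n>5\delta\Big]=-\infty .
$$
By the Arzelà–Ascoli theorem, $(u_n)$ is exponentially tight. It therefore suffices to prove matching upper and lower bounds on neighbourhoods of each point of $\mathcal X$. These also imply that $I$ is a good rate function [DZ, Theorem 4.1.11 and Lemma 1.2.18].

### 4.2 Removing the winding

For $u\in\mathcal X$, let $F(u)$ be the set of points of $\mathbb H$ that have no neighbourhood on which $u$ is constant. This set is periodic and closed in $\mathbb H$.

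**Lemma 9.** *Let $Q\subset F(u)$ be compact. There is a function $e(r)$, tending to $0$ as $r\to0$, with the following property. For each small $r$, there is a neighbourhood $O$ of $u$ such that, for all large $n$, on the event $\{u_n\in O\}$,*
$$
\sigma_z(r)<\infty\quad\text{and}\quad\big|\varphi_{\sigma_z(r)}(z)/n-u(z)\big|\le e(r)\qquad\text{for all }z\in Q .
$$

*Proof.* Let $Q\subset\{\operatorname{Im}z\le Y\}$, and put $\delta=\min_{z\in Q}\operatorname{osc}_{\overline B(z,r/2)}u>0$. Let $O$ consist of the functions within $\min(r,\delta/20)$ of $u$ on $\{\operatorname{Im}z\le Y+1\}$.

Suppose $u_n\in O$, $n$ is large and $z\in Q$. Then two curves whose labels differ by at least $\delta n/2$ meet $B(z,r)$. In particular, $t=\sigma_z(r)$ is finite. For any $l$, one of these two curves, say $\gamma^m$, satisfies $|m-l|\ge\delta n/4$.

Let $V$ be the downward ray from $z$. The values of $u$ at a point of $V\cap\gamma^l$ and at a point of $V\cap\gamma^m$ differ by at least $\delta/8$. Since $u$ is uniformly continuous on the strip, the number of alternations is bounded independently of $n$, $l$ and $z$. Lemma 6(c) gives $|\arg h_t'(z)|\le C(u,Q,r)$, which is negligible after division by $n$.

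Lemma 6(b) with $R=\sqrt r$ now proves the claim, with $e(r)=\sup_{z\in Q}\operatorname{osc}_{B(z,\sqrt r)}u+Cr^{1/4}$. ∎

### 4.3 Upper bound

Fix $u\in\mathcal X$. Put $g=u-u_\nu$, $F=F(u)$ and
$$
\bar I(u)=-\inf_{O\ni u}\limsup_{n\to\infty}\frac{\kappa_n}{n^2}\log\mathbb P[u_n\in O],
$$
where $O$ ranges over neighbourhoods of $u$. We show that $\bar I(u)\ge I(u)$. We may assume that $u$ is a limit of realizations of $u_n$ along a subsequence, since otherwise $\bar I(u)=\infty$. In particular, $g=0$ on $\mathbb R$.

*Step 1: measures on $F$.* Let $\mu$ be a finite signed measure on $\mathcal C$, compactly supported in $F$, with $\mathcal E(|\mu|)<\infty$. Write $\sigma_z=\sigma_z(r)$ and
$$N_t=\int\big(\varphi_{t\wedge\sigma_z}(z)-\ell(z)\big)\,d\mu(z).$$
By (2) and (3), this is an $L^2$-bounded martingale with
$$
\langle N\rangle_\infty=\frac\kappa{4\pi^2}\iint(G-G_{\sigma_z\wedge\sigma_w})(z,w)\,d\mu(z)\,d\mu(w).
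$$
On the event in Lemma 9, for large $n$,
$$
N_\infty\ge n\Big(\int g\,d\mu-o_r(1)\Big),\qquad\langle N\rangle_\infty\le\kappa\big(\mathcal E(\mu)+o_r(1)\big).
$$
The second bound uses (4) and dominated convergence. Since $\mathbb E\exp\big(\frac n\kappa N_\infty-\frac{n^2}{2\kappa^2}\langle N\rangle_\infty\big)\le1$, letting $r\to0$ gives
$$
\bar I(u)\ge\int g\,d\mu-\tfrac12\mathcal E(\mu).\tag{7}
$$
By truncation, (7) holds for every finite signed measure $\mu$ on $F$ with $\mathcal E(|\mu|)<\infty$ and $g\in L^1(|\mu|)$.

*Step 2: balayage.* Let $T$ be the first entrance time of a planar Brownian motion $B$ into $F\cup\mathbb R$. On a component $U$ of $\mathbb H\setminus F$, the function $u$ is constant. So $U$ is disjoint from its translates by nonzero multiples of $2\pi$, and its horizontal sections have length at most $2\pi$. It follows that $\sup_zE_zT<\infty$.

On $U$, the function $g$ equals $-\operatorname{Re}z/2\pi$ plus a bounded harmonic function. Optional stopping gives $g(z)=E_zg(B_T)$ and $E_z|g(B_T)|\le|g(z)|+C$.

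Given $f\in C_c^\infty(\mathcal C)$, let $\mu$ be the restriction to $F$ of $\int f(z)P_z[B_T\in\cdot\,]\,dz$. Since $g=0$ on $\mathbb R$, we have $\int g\,d\mu=(g,f)$. Balayage does not increase energy: if $G^F$ is the Green function of $\mathcal C\setminus F$, then
$$4\pi^2\mathcal E(\mu)=(f,Gf)-(f,G^Ff)\le4\pi^2\mathcal E(f).$$
Likewise $\mathcal E(|\mu|)\le\mathcal E(|f|)$. So (7) gives $\bar I(u)\ge(g,f)-\frac12\mathcal E(f)$.

Take $f=-2\pi\operatorname{div}v$, with $v$ a smooth compactly supported vector field. Then $\bar I(u)\ge2\pi(\nabla g,v)-\pi\int|v|^2$. Optimizing over $v$ yields $\bar I(u)\ge\pi\int|\nabla g|^2$, where the right side is infinite unless $\nabla g\in L^2$.

*Step 3: topology.* It remains to show that $u\in\mathcal M_\nu$ when $\nabla g\in L^2$. Suppose that $u(z)$ and $u(z')$ exceed $a+3\varepsilon$. Since the energy is finite, there is a horizontal line above $z$ and $z'$ on which $\operatorname{osc}g<\varepsilon$. As $u_\nu$ is increasing on this line, $u$ never drops by more than $\varepsilon$ when one moves to the right along it.

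Take a realization of $u_n$, with $n$ large, that is very close to $u$ on and below the line. Join each of $z$ and $z'$ to the line within the closure of a single gap. Along these two paths, $u>a+2\varepsilon$. Continuing to the right along the line connects $z$ to $z'$ in $\{u>a\}$. The set $\{u<a\}$ is treated symmetrically.

### 4.4 Lower bound

Fix $v\in\mathcal M_\nu$ with $I(v)<\infty$, and an open set $O\ni v$. We need the following uniqueness property:
$$
u\in\mathcal X\ \text{ and }\ u=v\text{ on }F(u)\cup\mathbb R\quad\Longrightarrow\quad u=v .\tag{8}
$$
To prove it, let $U$ be a component of $\mathbb H\setminus F(u)$, with $u=a$ on $U$. Then $v=a$ on $\partial U$. The connected set $\{v>a\}$ therefore either lies in $U$ or misses $U$. It contains $z+2\pi$ whenever it contains $z$, so it cannot lie in $U$. Similarly $\{v<a\}$ misses $U$. Hence $v=a$ on $U$, which proves (8).

Choose $g_k\in C_c^\infty(\mathcal C)$ such that $v_k=u_\nu+g_k\to v$ in $\mathcal X$ and such that $I_k=\pi\int|\nabla g_k|^2$ satisfies $\limsup_kI_k\le I(v)$. To construct them, replace $g=v-u_\nu$ by $\operatorname{sgn}(g)(\min(|g|,k)-1/k)_+$, cut off slowly at a large height, and mollify.

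*Tilting.* Put $f=-2\pi\Delta g_k$, so that $Gf=4\pi^2g_k$ and $\mathcal E(f)=2I_k$. Define $\mathbb Q=\mathbb Q_{n,k}$ by
$$
\frac{d\mathbb Q}{d\mathbb P}=\exp\Big(\frac n\kappa N^f_\infty-\frac{n^2}{2\kappa^2}\langle N^f\rangle_\infty\Big).
$$
By (5), $\mathbb Q$ is a probability measure with relative entropy at most $n^2I_k/\kappa$. So every event $D$ satisfies
$$
\mathbb Q[D]\log\frac1{\mathbb P[D]}\le\frac{n^2}\kappa I_k+\log2 .\tag{9}
$$
By Girsanov's theorem, for $t\le\sigma_z(r)$,
$$
\varphi_t(z)=\ell(z)+n\Big(g_k(z)-\frac{G_tf(z)}{4\pi^2}\Big)+M_t ,
$$
where $M$ is a $\mathbb Q$-martingale whose bracket is bounded by (3). Now use (4). For fixed $k$, $z$ and $r$, with $\mathbb Q$-probability tending to one, either $\sigma_z(r)=\infty$ or
$$|\varphi_{\sigma_z(r)}(z)/n-v_k(z)|\le o_r(1).$$

Let $Z_k=\{u\in\mathcal X:u=v_k\text{ on }F(u)\cup\mathbb R\}$. Comparing the last bound with Lemma 9, we see that every $u\notin Z_k$ has a neighbourhood $O_u$ with $\mathbb Q_{n,k}[u_n\in O_u]\to0$ as $n\to\infty$.

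*Compactness.* Fix $M_0>I(v)$. By §4.1 and (9), there is a compact set $\mathcal K\subset\mathcal X$ such that $\limsup_n\mathbb Q_{n,k}[u_n\notin\mathcal K]\le I_k/M_0$ for every $k$.

We claim that $Z_k\cap\mathcal K\subset O$ for large $k$. Otherwise, some $u^{(k)}\in Z_k\cap\mathcal K$ converge along a subsequence to a function $u\notin O$. Each point of $F(u)$ is a limit of points of $F(u^{(k)})$. Hence $u=v$ on $F(u)\cup\mathbb R$, which contradicts (8).

For large $k$, the compact set $\mathcal K\setminus O$ is thus covered by finitely many of the sets $O_u$. So $\liminf_n\mathbb Q_{n,k}[u_n\in O]\ge1-I_k/M_0$. By (9),
$$
\liminf_{n\to\infty}\frac{\kappa_n}{n^2}\log\mathbb P[u_n\in O]\ge-\frac{I_k}{1-I_k/M_0}.
$$
Let $k\to\infty$ and then $M_0\to\infty$. This completes the proof of Theorem 1. ∎

### 4.5 Proof of Corollary 5

For fixed $n$, the curves satisfy an LDP as $\kappa\to0$, with speed $1/\kappa$ and rate $\mathcal J_n$, in the uniform metric on parameterized simple multichords in the disc [AHP2, Theorem 1.1].

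On a given horizontal strip, a sufficiently small perturbation of $\gamma$ changes $H$ by at most $1$. So $d(u_n^{\gamma'},u_n^\gamma)\le4/n$ for all $\gamma'$ near $\gamma$. Put $D_\varepsilon=\{\gamma:d(u_n^\gamma,u)<\varepsilon\}$. For $n>8/\varepsilon$, the interior of $D_\varepsilon$ contains $D_{\varepsilon/2}$ and its closure lies in $D_{2\varepsilon}$. We can therefore choose $\kappa_n$ so small that
$$
-\inf_{D_{\varepsilon/2}}\mathcal J_n-1\le\kappa_n\log\mathbb P[D_\varepsilon]\le1-\min\Big(n^3,\inf_{D_{2\varepsilon}}\mathcal J_n\Big).
$$
Theorem 1, applied to this sequence, gives
$$
\limsup_nn^{-2}\inf_{D_{2\varepsilon}}\mathcal J_n\le I(u),\qquad\liminf_nn^{-2}\inf_{D_{\varepsilon/2}}\mathcal J_n\ge\inf_{d(u',u)\le\varepsilon}I(u').
$$
The corollary follows because $I$ is lower semicontinuous. ∎

## 5. Mesoscopic blocks

From now on, $\kappa$ and $f$ are fixed and $n$ is large. Constants may depend on $\kappa$ and $f$, but not on the starting points. Put $\Sigma_s=\{1/(sY)\le\operatorname{Im}z\le sY\}$, with $Y$ chosen so that $\operatorname{supp}f\subset\Sigma_1$. By (1), on $\Sigma_4$,
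$$
\operatorname{Re}L'\ge cn,\qquad|L'|+|L''|\le Cn .\tag{10}
$$

Let $K$ be an integer in $[\frac12n^{1/4},n^{1/4}]$. Choose $J$ so that all bands in a period have size $K$, except for one whose size lies in $[K,2K)$.

By Theorem 2, there is $\tau=C\log n$ such that the event $\mathcal R=\{|H-\ell|\le\tau\text{ on }\Sigma_4\}$ has probability at least $1-n^{-2}$. Hence the $\gamma^J$-measurable event
$$
\mathcal A=\{\mathbb P[\mathcal R^c\mid\gamma^J]\le1/n\}
$$
has probability at least $1-1/n$. Put $\eta=\tau/\sqrt K$ and $\bar H=\mathbb E[H\mid\gamma^J]$.

For a band $\Omega$ between $\gamma^j$ and $\gamma^k$, of size $K'=k-j$, define
$$
\Lambda=k+\frac{iK'}\pi\log\psi,\qquad\xi=\operatorname{Re}\Lambda-\frac{j+k}2,\qquad\delta=\frac{K'}2-|\xi|,\qquad m_\Omega=\frac{j+k-1}2 .
$$
The map $\Lambda$ sends $\Omega$ conformally onto the strip $\{j<\operatorname{Re}\zeta<k\}$. The function $\delta$ measures the distance to the sides of that strip. The **core** of the band is $\Omega^\circ=\{\delta\ge\sqrt K\}$.

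**Lemma 10.** *On $\mathcal A$, every band has the following properties.*

(a) *The horizontal sections of $\Omega\cap\Sigma_4$ have diameter $O(K/n)$. On $\Omega\cap\Sigma_3$, both $|\bar H-\ell|$ and $|\operatorname{Re}\Lambda-\ell|$ are at most $2\tau$. The set $\{\delta\le3\sqrt K\}\cap\Sigma_1$ has area $O(\sqrt K/n)$.*

(b) *For $z\in\Omega^\circ\cap\Sigma_2$,*
$$B(z,c\sqrt K/n)\subset\Omega,\qquad\Lambda'(z)=L'(z)(1+O(\eta)),\qquad|\psi(z)|\ge e^{cn/K}.$$

(c) *If $z\in\Omega^\circ\cap\Sigma_1$, $z'\in\Omega^\circ$ and $\operatorname{Im}\Lambda(z')=\operatorname{Im}\Lambda(z)$, then $|z-z'|=O(K/n)$ and $\Lambda'(z')/\Lambda'(z)=1+O(\eta)$.*

(d) *Put $\lambda=1+(\pi b-1)/K'$. On $\Omega^\circ\cap\Sigma_1$,*
$$\varphi^J=m_\Omega+\lambda\xi-b\operatorname{Arg}L'+O(\eta).$$

*Proof.* (a) On $\mathcal A$, the event $\mathcal R$ has positive conditional probability. So within $\Sigma_4$ we have $|\ell-j|\le\tau$ on $\gamma^j$, $|\ell-k|\le\tau$ on $\gamma^k$, and $j-\tau\le\ell\le k+\tau$ on $\Omega$. Together with (10), this bounds the sections. It also gives $|\bar H-\ell|\le\tau+3K/n$.

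The harmonic function $\operatorname{Re}\Lambda-\ell$ is bounded by $3K$ on $\Omega\cap\Sigma_4$, and by $\tau$ on the parts of the two curves in $\Sigma_4$. By Beurling's estimate, it is bounded on $\Omega\cap\Sigma_3$ by $\tau+CK\sqrt{K/n}\le2\tau$. The area bound now follows from (10).

(b) By (a), $\ell(z)$ differs from both $j$ and $k$ by at least $\sqrt K-2\tau$. By (10), the ball $B(z,c\sqrt K/n)$ therefore misses both curves. The gradient estimate for $\operatorname{Re}(\Lambda-L)$ on this ball gives $|\Lambda'(z)-L'(z)|\le Cn\eta$.

Next, iterate Beurling's estimate across the slab $1/(4Y)\le\operatorname{Im}w\le1/(2Y)$. This shows that the base has harmonic measure at most $e^{-cn/K}$ from $z$. On the other hand, that harmonic measure is at least $c\sin(\arg\psi(z))/(1+|\psi(z)|)$, and $\sin\arg\psi(z)\ge c/\sqrt K$ in the core. The bound on $|\psi|$ follows.

(c) Follow the horizontal segment from $\Lambda(z)$ to $\Lambda(z')$, which has length at most $2K$. By (b), its preimage moves at speed $O(1/n)$ as long as it stays in $\Sigma_2$. So it never leaves $\Sigma_2$, and both claims follow from (b) and (10).

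(d) We first show that
$$
\arg\psi'(z)=\arg\psi(z)-\frac\pi2+\operatorname{Arg}\Lambda'(z).\tag{11}
$$
This holds modulo $2\pi$ by the definition of $\Lambda$, so only the branch needs checking. Let
$$\alpha(w,w')=\arg\frac{\psi(w)-\psi(w')}{w-w'}$$
be the continuous branch on $(\Omega\cup\text{base})^2$ that vanishes when both points lie on the base. Then $\alpha(z,z)=\arg\psi'(z)$. With $x=\psi^{-1}(0)$, we have $\alpha(z,x)=\arg\psi(z)-\arg(z-x)$, both arguments being in $(0,\pi)$.

Move $w'$ from $x$ to $z$ along $\Gamma=\psi^{-1}([0,\psi(z)])$, which lies in the core. Then $\arg(\psi(z)-\psi(w'))$ is constant. The tangent direction of $\Gamma$ is $i/\Lambda'$, and by (b) and (10) it has positive imaginary part in $\Sigma_2$. So $\Gamma$ can cross the horizontal line through $z$ only upwards, and $\Gamma\setminus\{z\}$ lies below that line. Hence $\arg(z-w')$ stays in $(0,\pi)$ and tends to $\frac\pi2-\operatorname{Arg}\Lambda'(z)$. This proves (11).

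Finally, $\arg\psi=\frac\pi2-\pi\xi/K'$ and $\ell^J=m_\Omega+(1-1/K')\xi+O(K/|\psi|)$. Combining these with (11) and (b) gives (d). ∎

The next lemma says that a block forgets its starting points.

**Lemma 11.** *Consider two half-watermelon SLEs in $\mathbb H$ with target $\infty$, each with $p\le n$ curves starting in $[-1,1]$. They can be coupled so that the following holds with probability at least $1-C/n$. On $\{|w|>n^4\}$, the first labelled configuration is the pull-back of the second by a conformal map $\Phi$ with $|\Phi(w)-w|\le n^4$.*

*Proof.* Couple the driving processes $x$ and $\tilde x$ of (P2) by reflection [LR], and let them coincide after they meet. The drift is the gradient of a concave function on a convex chamber. So until the meeting time, $|x_t-\tilde x_t|\le2\sqrt n+2\sqrt\kappa B_t$ for a Brownian motion $B$. The processes therefore meet before time $T=n^3$ with probability at least $1-C/n$.

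The process $|x_t|^2-(4p(p-1)+\kappa p)t$ is a local martingale. Hence $\mathbb P[\sup_{t\le T}|x_t|\ge n^3]\le C/n$, and the same holds for $\tilde x$. Outside these events, both hulls at time $T$ have radius $O(n^3)$. A mapping-out function moves points by at most three times the radius of its hull [La, §3.4]. Take $\Phi=\tilde g_T^{-1}\circ g_T$. ∎

## 6. Proof of Theorem 3

*Step 1: $(X^J,f)$ is asymptotically Gaussian.* On $\mathcal A$, every point of $\Sigma_1$ lies within $O(K/n)$ of $\gamma^J$. By (4), $(|f|,G^J|f|)\to0$ in probability. Since $G_\infty\le G^J$, (5) shows that $\langle N^f\rangle_\infty$ is bounded and converges to $\kappa\mathcal E(f)$ in probability.

Therefore $N^f_\infty\Rightarrow\mathcal N(0,\kappa\mathcal E(f))$. By Lemma 7, $(X^J,f)$ has the same limit.

*Step 2: $H$ may be replaced by $\bar H$.* On $\mathcal A$, each band contributes $O(K^2/n)$ to $(H-\bar H,f)$. The contributions are conditionally independent and centred. So the conditional variance is $O(K^3/n)$, which tends to $0$.

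It remains to show that $(Z-X^J,f)\to0$ in probability, where $Z=\bar H-\ell-b\operatorname{Arg}L'$.

*Step 3: the edges of the bands are negligible.* Let $\chi$ be the piecewise linear function of $\delta$ that vanishes for $\delta\le2\sqrt K$ and equals $1$ for $\delta\ge3\sqrt K$. Let $\rho$ be a radial mollifier of radius $n^{-2}$, and put $\tilde X=X^J*\rho$. By (6),
$$
\mathbb E(X^J-\tilde X,f)^2\le\kappa\mathcal E(f-f*\rho)\to0,\qquad\mathbb E\tilde X(z)^2\le C\log n\quad(z\in\Sigma_1).
$$
On $\mathcal A$, the part of $\Sigma_1$ where $\chi\ne1$ has area $O(K^{-1/2})$ per period, and $|Z|\le C\tau$ on $\Sigma_1$. By the Cauchy–Schwarz inequality, $(Z-\tilde X,(1-\chi)f)\to0$ in probability.

On the support of $\chi f$ we have $\tilde X=X^J$, by harmonicity and Lemma 10(b). By Lemma 10(d), on that set
$$
Z-\tilde X=D+O(\eta),\qquad\text{where }D=\bar H-m_\Omega-\lambda\xi .
$$
By Lemma 10(a), $|D|\le C\tau$ on $\Omega\cap\Sigma_3$. Put $f_\Omega=\chi f\mathbf 1_\Omega$. There are at most $n/K$ bands per period. So it suffices to prove that $\int Df_\Omega=o(K/n)$ on $\mathcal A$, uniformly over the bands.

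*Step 4: mirror symmetry.* Let $z\mapsto z^*$ be the reflection of $\Omega$ defined by $\psi(z^*)=-\overline{\psi(z)}$. It preserves $\operatorname{Im}\Lambda$ and $\chi$, and it changes the sign of $\xi$. By Lemma 10(c), on the support of $f_\Omega$ it moves points by $O(K/n)$ and has absolute Jacobian $1+O(\eta)$. Hence
$$
\int D(z^*)f_\Omega(z)\,dz=\int Df_\Omega+O(\tau\eta K/n).\tag{12}
$$

The function $H^*(z)=2m_\Omega-H(z^*)$ is, almost everywhere, the height function of the reflected inner curves. Given $\gamma^J$, these curves form a half-watermelon SLE with reflected starting points. Couple a copy of $H$ with a copy of $H^*$ by Lemma 11. With probability $1-O(1/n)$, we then have $H=H^*\circ\Theta$ near the support of $f_\Omega$, where $\Theta=\psi^{-1}\circ\Phi\circ\psi$.

By Lemma 10(b) and Cauchy's estimate, $\Theta$ is within $O(e^{-cn/K})$ of the identity in $C^1$ on a $c/n$-neighbourhood of that support. The function $f_\Omega$ is $O(n)$-Lipschitz, and both height functions lie within $K$ of $m_\Omega$. So a change of variables gives $\int(H-H^*)f_\Omega=O(e^{-cn/K})$ when the coupling succeeds. When it fails, the integral is $O(K^2/n)$.

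Take conditional expectations and use $\xi(z^*)=-\xi(z)$. This gives
$$
\int\big(D(z)+D(z^*)\big)f_\Omega(z)\,dz=O(K^2/n^2).\tag{13}
$$
By (12) and (13), $\int Df_\Omega=O\big((\tau\eta+K/n)K/n\big)$. This is $o(K/n)$, because $\tau\eta=O(n^{-1/8}\log^2n)$. ∎

## 7. Proof of Theorem 4

*Step 1: the position within a band is nearly uniform.* Condition on $\gamma^J$, on the event $\mathcal A$. By Lemma 10(a), with probability $1-O(K^{-1/2})$ the random point $z$ lies in a band of size exactly $K$ and satisfies $\delta(z)\ge2\sqrt K$.

In each band, $\Lambda(z)$ has density $(f/|\Lambda'|^2)\circ\Lambda^{-1}$. By Lemma 10(c), this density varies by $O(\eta/n^2)$ along each horizontal segment of $\Lambda(\Omega^\circ)$. The segments on which it does not vanish identically lie in $\Lambda(\Omega^\circ\cap\Sigma_2)$, a set of area $O(Kn)$.

Sum over the bands. It follows that the law of $\xi(z)$ is within $O(\eta)$, in total variation, of the uniform law on $(-K/2,K/2)$.

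*Step 2: comparing two systems.* Consider a second system, marked by tildes, with $\tilde n\in[n,2n]$ curves, arbitrary starting points, and a fixed density $\tilde f$. Use $K=\lfloor n^{1/4}\rfloor$ for both systems.

By Step 1, we can couple the conditioning curves and the sampled points so that, with probability $1-O(\eta)$, both systems are in the situation of Step 1 and $\xi(z)=\tilde\xi(\tilde z)$. Then $\psi(z)$ and $\tilde\psi(\tilde z)$ have the same argument, and both have modulus at least $e^{cn/K}$.

Multiply one of the two maps by a constant in $(0,1]$ so that $\psi(z)=\tilde\psi(\tilde z)$. This keeps the starting points of the inner curves in $[-1,1]$, and it changes the corresponding $\Lambda$ only by a constant. Now couple the $K-1$ inner curves of the two bands by Lemma 11, and put $\Theta=\tilde\psi^{-1}\circ\Phi\circ\psi$.

Let $\varepsilon_n=n^{-1/40}$. For $|w|\le2/\varepsilon_n$, Lemma 10(b) and (10) give
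$$
\Lambda\big(z+w/L'(z)\big)-\Lambda(z)=w\,(1+O(\eta)),
$$
and the same holds for the second system. In this region we also have
$$\tilde\Lambda\circ\Theta-\tilde\Lambda(\tilde z)=\Lambda-\Lambda(z)+O(e^{-cn/K}).$$
Therefore, for $|w|\le1/\varepsilon_n$,
$$
\tilde L'(\tilde z)\big(\Theta(z+w/L'(z))-\tilde z\big)=w+O(\eta/\varepsilon_n).
$$
Since $\eta/\varepsilon_n=o(\varepsilon_n)$, the configurations $S_n$ and $\tilde S_{\tilde n}$ are $\varepsilon_n$-close with probability at least $1-\varepsilon_n$.

*Step 3: construction of the limit.* Take reference systems with $n=2^p$, equally spaced starting points and one fixed density. Glue the couplings of consecutive systems from Step 2. By the Borel–Cantelli lemma, almost surely $S_{2^p}$ and $S_{2^{p+1}}$ are $\varepsilon_{2^p}$-close for all large $p$, say through maps $\Phi_p$.

As $q\to\infty$, the compositions $\Phi_q\circ\dots\circ\Phi_p$ converge uniformly on $B(0,\varepsilon_{2^p}^{-1}-1)$ to a map $\Psi_p$. It satisfies $|\Psi_p(w)-w|\le C\varepsilon_{2^p}$ and $\Psi_p=\Psi_{p+1}\circ\Phi_p$. By Cauchy's estimate, $\Psi_p$ is univalent on $B(0,1/(2\varepsilon_{2^p}))$, and the images of these discs exhaust $\mathbb C$.

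The push-forwards of the $S_{2^p}$ by the maps $\Psi_p$ are consistent, and they define $S_\infty$. An arbitrary system with $n$ curves can be compared by Step 2 with the reference system for which $2^p\in[n,2n]$. Since $C\varepsilon_n\le n^{-1/50}$ for large $n$, this gives the asserted coupling.

*Step 4: properties of the limit.* In every disc, $S_\infty$ is a conformal image of a piece of a finite system away from its starting points. So it is a locally finite family of disjoint simple curves with no endpoints and no loops. Each curve therefore tends to infinity in both directions.

By Theorem 2 and (10), with probability at least $1-n^{-2}$ the height function of $S_n$ is $\operatorname{Re}w+O(\log n)$ on $B(0,1/\varepsilon_n)$, up to an additive constant. The Borel–Cantelli lemma along $n=2^p$ gives the bound $\operatorname{Re}w+O(\log|w|)$ for $S_\infty$.

Finally, fix $w_0\in\mathbb C$ and replace $z$ by $z+w_0/L'(z)$. By (10), this changes the law of $z$ by $O(1/n)$ in total variation, and it changes $L'(z)$ by a factor $1+O(1/n)$. So $S_n-w_0$ and $S_n$ have the same limit law, and $S_\infty$ is translation invariant. ∎

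## References

- [AHP1] O. Abuzaid, V. O. Healey, E. Peltola, *Large deviations of Dyson Brownian motion on the circle and multiradial SLE$_{0+}$*, arXiv:2407.13762.
- [AHP2] O. Abuzaid, V. O. Healey, E. Peltola, *Multiradial Schramm–Loewner evolution: infinite-time large deviations and transience*, arXiv:2604.13387.
- [BEY] P. Bourgade, L. Erdős, H.-T. Yau, *Universality of general β-ensembles*, Duke Math. J. 163 (2014).
- [Ca] J. Cardy, *Stochastic Loewner evolution and Dyson's circular ensembles*, J. Phys. A 36 (2003).
- [CLM] A. Campbell, K. Luh, V. Margarint, *Rate of convergence in multiple SLE using random matrix theory*.
- [dMS] A. del Monaco, S. Schleißinger, *Multiple SLE and the complex Burgers equation*, arXiv:1506.04679.
- [Du] J. Dubédat, *SLE and the free field: partition functions and couplings*, J. Amer. Math. Soc. 22 (2009).
- [DZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
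- [GZ] A. Guionnet, O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002).
- [HK] I. Hotta, M. Katori, *Hydrodynamic limit of multiple SLE*, arXiv:1712.02049.
- [HL] V. O. Healey, G. F. Lawler, *N-sided radial Schramm–Loewner evolution*, Probab. Theory Related Fields 181 (2021).
- [HPW] C. Huang, E. Peltola, H. Wu, *Multiradial SLE with spiral: resampling property and boundary perturbation*, arXiv:2509.22045.
- [HS] I. Hotta, S. Schleißinger, *Limits of radial multiple SLE and a Burgers–Loewner differential equation*, arXiv:1904.02556.
- [HWY] C. Huang, H. Wu, L. Yang, *Multiple SLEs and Dyson Brownian motion: transition density and Green's function*, arXiv:2311.06789.
- [Jo] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).
- [KK1] M. Katori, S. Koshida, *Gaussian free fields coupled with multiple SLEs driven by stochastic log-gases*, arXiv:2001.03079.
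- [KK2] M. Katori, S. Koshida, *Three phases of multiple SLE driven by non-colliding Dyson's Brownian motions*, arXiv:2011.10291.
- [La] G. F. Lawler, *Conformally Invariant Processes in the Plane*, Amer. Math. Soc., 2005.
- [LR] T. Lindvall, L. C. G. Rogers, *Coupling of multidimensional diffusions by reflection*, Ann. Probab. 14 (1986).
- [MS1] J. Miller, S. Sheffield, *Imaginary geometry I: interacting SLEs*, Probab. Theory Related Fields 164 (2016).
- [MS2] J. Miller, S. Sheffield, *Imaginary geometry II*, Ann. Probab. 44 (2016).
- [MT] *Multi-time Loewner energy: rate function for large deviation*, arXiv:2602.20642.
- [PW] E. Peltola, Y. Wang, *Large deviations of multichordal SLE$_{0+}$, real rational functions, and zeta-regularized determinants of Laplacians*, arXiv:2006.08574.
- [RS] S. Rohde, O. Schramm, *Basic properties of SLE*, Ann. of Math. 161 (2005).
- [SS] O. Schramm, S. Sheffield, *A contour line of the continuum Gaussian free field*, Probab. Theory Related Fields 157 (2013).
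- [VV] B. Valkó, B. Virág, *Continuum limits of random matrices and the Brownian carousel*, Invent. Math. 177 (2009).
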